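\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Two squares and four biquadrates]{Divisors near the square root, and sums of two squares and four biquadrates}
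\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula for the number of representations of every large integer $n$ as a sum of two squares and four fourth powers. The main step is to show that $n-y_1^4-\cdots-y_4^4$ rarely has a divisor close to $\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\tau(m;y,z)$ for the number of divisors $d$ of $m$ with $y<d\le z$. Ford \cite{F} found the order of the number of $m\le x$ with $\tau(m;y,2y)\ge1$. Ford, Gabdullin and Pratt \cite{FGP} did the same for $\tau(m;y,2y)\ge r$, with $r$ up to $(\log y)^{\log 4-1-\delta}$ when $y\le\sqrt x$. One of the main reasons for studying such counts is their use, begun by Hooley \cite{H57,H79}, in additive problems containing two squares. There $m$ runs over a sequence rather than an interval, and $y$ is close to $\sqrt m$. This paper settles a problem of that kind.

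Let $R(n)$ be the number of solutions in positive integers of
\[
n=x_1^2+x_2^2+y_1^4+y_2^4+y_3^4+y_4^4,
\]
and put
\[
S_k(q,a)=\sum_{r=1}^q e\Big(\frac{ar^k}{q}\Big),\qquad
\fS(n)=\sum_{q=1}^\infty\ \sum_{\substack{1\le a\le q\\(a,q)=1}}\frac{S_2(q,a)^2S_4(q,a)^4}{q^6}\,e\Big(\frac{-an}{q}\Big).
\]
The reciprocals of the six exponents add up to $2$. Thus even square-root cancellation in every Weyl sum gives a minor arc bound as large as the main term.

Hooley \cite{H81} obtained the asymptotic formula for two squares and three cubes, which lies at the same barrier. For four biquadrates, Friedlander and Wooley \cite{FW} showed that the formula holds for all but $O(X^{1/4+\eps})$ integers $n\le X$, and Zhao \cite{Z} lowered the exponent to $1/8+\eps$. That $R(n)>0$ for all large $n$ follows from \cite[Corollary 1.2]{FW} under the Generalized Riemann Hypothesis and the Elliott--Halberstam conjecture. We know of no earlier unconditional proof.

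\begin{theorem}\label{th1}
For all large $n$ we have $\fS(n)\asymp1$ and
\[
R(n)=\frac{\pi}{4}\,\Gamma(5/4)^4\,\fS(n)\,n+O\bigg(\frac{n}{\sqrt{\log\log\log n}}\bigg).
\]
In particular, every large integer is a sum of two squares and four biquadrates.
\end{theorem}

The proof rests on a weighted form of the next result. For $\by\in\N^4$ put
\[
m(\by)=n-y_1^4-y_2^4-y_3^4-y_4^4 .
\]
The number of $\by$ with $m(\by)>0$ is asymptotic to $\Gamma(5/4)^4n$.

\begin{theorem}\label{th2}
Let $K=\exp\{(\log\log n)^{4/5}\}$. Then
\[
\#\big\{\by\in\N^4: m(\by)>0,\ \tau\big(m(\by);\sqrt n/K,K\sqrt n\big)\ge1\big\}\ll\frac{n}{\sqrt{\log\log\log n}}.
\]
\end{theorem}

\subsection{Heuristic argument}
Let $\chi$ be the non-principal character modulo $4$. Then $R(n)$ is essentially the sum of $\chi(d)$ over all $\by$ and all $d\mid m(\by)$. We follow the plan of \cite{H57}. The divisors that are not close to $\sqrt n$ should give the main term. The others should be negligible, because few integers have such a divisor, and when there are many the values $\chi(d)$ cancel. The cancellation is supplied by a theorem of de la Bret\`eche and Tenenbaum \cite{BT}. For $m$ in an interval, the rarity is part of the theory in \cite{F,FGP}. For $m=m(\by)$ it has to be proved afresh, and we do not use the theorems of those two papers.

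Both tasks lead to the sums
\begin{equation}\label{heur}
\sum_{q}\frac1q\Big|\sum_{(a,q)=1}e(-an/q)f(a/q)^4\Big|,\qquad f(\alpha)=\sum_{y\le n^{1/4}}e(\alpha y^4).
\end{equation}
Square-root cancellation in $f$ would bound the terms with $q\asymp\sqrt n/H$ by $n/H$. The large sieve gives $nH$, and counting divisors gives slightly more than $n$. So we must gain something for every $H$.

The gain comes from prime factors of the variables. Almost every $y$ has a prime factor $p$ in any long range, so $f(\alpha)$ is essentially a combination of shorter sums $g(p^4\alpha)$. The map $a\mapsto ap^4$ permutes the reduced residues modulo $q$. When $H$ is large we may take $p$ larger than every power of $\log n$. Averaging over $p$ then reduces the fourth moment of $g$, because few characters are nearly constant on such primes.

When $H$ is small we must take $p$ smaller than $\log n$, and this fails. Instead we use the phase $e(-an/q)$. Extract a prime $p_i$ from each of the four variables and replace $a$ by $a/(p_1p_2p_3p_4)^4$. The $i$th Weyl sum no longer depends on $p_i$, while the phase depends on all four primes. A box norm inequality now gives cancellation for all but a sparse set of fractions $a/q$. A third prime factor is used to show that the fourth moment cannot concentrate on that set.

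Several of the tools are borrowed. Inserting prime factors by the Tur\'an--Kubilius inequality is the device of Daboussi and K\'atai \cite{Ka}. Shortening a Weyl sum by dilation while keeping the denominator is used by Liu and Zhao \cite{LZ} and by Br\"udern and Wooley \cite{BW}. Lemma \ref{lem:large} is a truncated form of Vaughan's $p$-adic differencing \cite{V86}, and box norms are taken from the work of Gowers \cite{Go}.

\subsection{Notation}
We write $e(\alpha)=e^{2\pi\mathrm{i}\alpha}$, and $\tau,\omega,\varphi$ have their usual meanings. The letter $p$ is reserved for primes, and $p\sim M$ means $M<p\le2M$. A starred sum runs over the reduced residues modulo $q$, and $\bar t$ is the inverse of $t$ modulo $q$. Averages over finite sets are denoted by $\E$. The letter $C$ stands for an absolute constant that may change from line to line. Throughout, $n$ is large and
\[
P=n^{1/4},\quad Q=n^{1/2},\quad q_0=n^{1/100},
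\]
\[
L=\log\log n,\quad K=\exp(L^{4/5}),\quad K_0=\exp(L^4).
\]

\subsection{The primary reduction}
Let $\cM_1,\cM_2,\cM_3$ be the sets of powers of two $M$ with $\log M$ in
\[
[L^{2/3},L^{3/4}],\qquad[L^2,L^3],\qquad[L^5,L^6],
\]
respectively. Let $\cP_j$ be the set of primes with $p\sim M$ for some $M\in\cM_j$. Let $\omega_j(y)$ be the number of primes of $\cP_j$ dividing $y$, and put $\lambda_j=\sum_{p\in\cP_j}1/p\asymp\log L$. Fix a smooth non-decreasing function $\psi_0$ with $\psi_0(t)=0$ for $t\le1$ and $\psi_0(t)=1$ for $t\ge2$. Define
\[
\Psi(\bv)=\psi_0\big(L(1-v_1^4-\cdots-v_4^4)\big)\prod_{i=1}^4\psi_0(Lv_i),\qquad
W(\by)=\prod_{i=1}^4\prod_{j=1}^3\frac{\omega_j(y_i)}{\lambda_j},
\]
\[
U(\by)=\Psi(\by/P)W(\by),\qquad T(q,a)=\sum_{\by}U(\by)\,e\Big(\frac{-a\,m(\by)}{q}\Big).
\]
The weight $U$ is non-negative, and on its support $n/L\le m(\by)\le n$. Both theorems follow from a version of \eqref{heur} with this weight.

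\begin{prop}\label{prop}
\begin{enumerate}
\item[(a)] We have
\[
\sum_{q_0<q\le Q/K_0}\frac1q\sums_a|T(q,a)|\ll\frac{n}{\log n}.
\]
\item[(b)] Let $\cQ$ be a set of at most $4Q/K$ integers in $(Q/K_0,QK]$. For each $q\in\cQ$, suppose that either $\epsilon_q=1$, or $4\mid q$ and $\epsilon_q=\chi$. Then
\[
\sum_{q\in\cQ}\frac1q\Big|\sums_a\epsilon_q(a)T(q,a)\Big|\ll n\exp(-L^{2/3}/300).
\]
\end{enumerate}
\end{prop}

In (b) the moduli may exceed $\sqrt n$, provided that they are sparse. The weak error terms in the theorems come from removing the weight $U$. Section 2 collects the tools, Section 3 derives the theorems, and Sections 4 and 5 prove the two parts of the proposition.

\section{Preliminaries}

We first list the results that we quote. For $(a,q)=1$, Gauss's evaluation of $S_2$ gives
\begin{equation}\label{gamma}
\gamma(q,a):=\frac{S_2(q,a)^2}{q^2}=\begin{cases}\chi(q)/q&\text{if }4\nmid q,\\ 2\mathrm{i}\chi(a)/q&\text{if }4\mid q.\end{cases}
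\end{equation}
Let $\varpi$ be multiplicative, with $\varpi(p)=p^{-1/2}$ and $\varpi(p^\nu)=p^{-\nu/4}$ for $\nu\ge2$. By \cite[Theorem 4.2 and Lemma 4.3]{V}, for $(a,q)=1$ we have
\begin{equation}\label{gauss}
|S_4(q,a)|\le C^{\omega(q)}\varpi(q)\,q .
\end{equation}
An Euler product shows that, for every fixed $C$,
\begin{equation}\label{conv}
\sum_{q\ge1}C^{\omega(q)}\varpi(q)^4q^{1/3}<\infty .
\end{equation}

Put $F_0(\bz)=z_1^4+z_2^4-z_3^4-z_4^4$. Greaves \cite{Gr} proved that
\begin{equation}\label{paucity}
\#\big\{\bz\in[1,Z]^4\cap\N^4: F_0(\bz)=0,\ \{z_1,z_2\}\ne\{z_3,z_4\}\big\}\ll Z^{11/6+\eps}.
\end{equation}

Hooley's function and its twist by $\chi$ are
\[
\Delta(m)=\sup_u\tau(m;e^u,e^{u+1}),\qquad
\Delta(m,\chi)=\sup_{u,\ 0\le v\le1}\Big|\sum_{\substack{d\mid m\\ e^u<d\le e^{u+v}}}\chi(d)\Big| .
\]
Koukoulopoulos and Tao \cite{KT}, and de la Bret\`eche and Tenenbaum \cite{BT}, proved respectively that
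\begin{equation}\label{delta}
\begin{split}
\sum_{m\le x}\Delta(m)&\ll x(\log\log x)^{11/4},\\
\sum_{m\le x}\Delta(m,\chi)^2&\ll x\exp\big\{C\sqrt{\log\log x\,\log\log\log x}\big\}.
\end{split}
\end{equation}

Finally, Elliott's form \cite{El} of the Tur\'an--Kubilius inequality gives, for fixed $k\ge1$ and $P^{1/2}\le Z\le4P$,
\begin{equation}\label{TK}
\sum_{y\le Z}\Big|\frac{\omega_j(y)}{\lambda_j}-1\Big|^k\ll_k\frac{Z}{(\log L)^{k/2}}.
\end{equation}

Call an arithmetic function $G\ge0$ \emph{admissible} if $G(uv)\le G(u)\tau(v)^2$ whenever $(u,v)=1$, and put
\[
\overline G=\frac1{\log n}\sum_{u\le n}\frac{G(u)}{u}.
\]
Let $\rho(m)=\sum_{d\mid m}\chi(d)$ and $\omega_*(m)=\omega(m)+\#\{p:p^2\mid m\}$. The following functions are admissible, and the bounds are classical or follow from \eqref{delta}:
\begin{equation}\label{means}
\begin{array}{c|ccccc}
G&1,\ \rho&\tau&(3/2)^{\omega_*}&\Delta&\Delta(\cdot,\chi)^2\\ \hline
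\overline G\ll&1&\log n&(\log n)^{1/2}&L^{11/4}&\exp(L^{3/5})
\end{array}
\end{equation}

\begin{lem}\label{lem:sieve}
Let $G$ be admissible, and let $\cB\subset[1,4P]^3$ be a box with sides of length at least $P^{1/2}$. Let $F(\bz)=h\pm z_1^4\pm z_2^4\pm z_3^4$, where $h$ is an integer with $|h|\le n^2$. Then, uniformly in $h$ and $\cB$,
\[
\sum_{\substack{\bz\in\cB\\F(\bz)\ne0}}G(|F(\bz)|)\ll_G\overline G\,\Vol\cB .
\]
\end{lem}

\begin{proof}
We use the following case of a theorem of Chan, Koymans, Pagano and Sofos \cite[Theorem 1.9]{CKPS}. Suppose that a finite sequence $(c_i)$ of positive integers of size $X^{O(1)}$ has $g(d)X+O(X^{9/10})$ terms divisible by $d$, for every $d\le X^{1/100}$. Suppose that $g\ge0$ is multiplicative and
\begin{equation}\label{gp}
g(p)=1/p+O(p^{-3/2}),\qquad g(p^\nu)\ll p^{-3\nu/4}.
\end{equation}
Then
\[
\sum_iG(c_i)\ll\frac{X}{\log X}\sum_{u\le X}G(u)g(u),
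\]
with a constant depending only on $G$ and on the constants in the hypotheses.

Take $X=\Vol\cB$, and let $g(d)$ be the proportion of $\bz$ modulo $d$ with $d\mid F(\bz)$. Splitting $\cB$ into residue classes gives the required count with error $O(dXP^{-1/2})=O(X^{9/10})$. This error also covers the zeros of $F$. By orthogonality and \eqref{gauss},
\[
p^\nu g(p^\nu)=1+O\Big(\sum_{k=1}^\nu p^k\varpi(p^k)^3\Big),
\]
which gives \eqref{gp}.

It remains to replace $g(u)$ by $1/u$. For squarefree $u$ we have $ug(u)\le\sum_{v\mid u}C^{\omega(v)}v^{-1/2}$. Separating the squarefull part of $u$ and using admissibility,
\[
\sum_{u\le X}G(u)g(u)\le\sum_{u\le X}\frac{G(u)}{u}\ \sum_{v}\frac{C^{\omega(v)}\tau(v)^2}{v^{3/2}}\sum_{s\text{ squarefull}}\tau(s)^2g(s).
\]
The last two sums are bounded, $X\le n$, and $\log X\asymp\log n$.
\end{proof}

Since Lemma \ref{lem:sieve} needs only three variables, we may place any weight on the fourth.

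\begin{lem}\label{lem:weight}
If $G$ is admissible, then
\[
\sum_{m(\by)>0}|U(\by)-1|\,G(m(\by))\ll_G\frac{n\overline G}{\sqrt{\log L}},\qquad
\sum_{\by}U(\by)G(m(\by))\ll_G n\overline G .
\]
\end{lem}

\begin{proof}
We have $|U-1|\le|W-1|+(1-\Psi)$. With $X_{ij}=|\omega_j(y_i)/\lambda_j-1|$,
\[
|W-1|\le\prod_{i,j}(1+X_{ij})-1\ll\sum_{i,j}\big(X_{ij}+X_{ij}^{12}\big).
\]
For each term, fix $y_i$, apply Lemma \ref{lem:sieve} to the other three variables, and sum over $y_i$ by \eqref{TK}. The result is $O(n\overline G/\sqrt{\log L})$.

The $\by$ with $m(\by)>0$ and $\Psi(\by/P)\ne1$ lie in $O(L^3)$ cubes of side $P/L$. By Lemma \ref{lem:sieve}, each cube contributes $O(n\overline G/L^4)$. This proves the first bound. The second follows from the first and Lemma \ref{lem:sieve}.
\end{proof}

\begin{lem}\label{lem:small}
For $q\le q_0$ and $(a,q)=1$ we have
\[
T(q,a)=nVe(-an/q)\,\widetilde S(q,a)^4+O(n^{4/5}),
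\]
where $V=\Gamma(5/4)^4+O(1/L)$ and $|\widetilde S(q,a)|\le C^{\omega(q)}\varpi(q)$. If $q\le\exp(L^{2/3})$, then $\widetilde S(q,a)=S_4(q,a)/q$.
\end{lem}

\begin{proof}
Let $t$ run over the products $p_1p_2p_3$ with $p_j\in\cP_j$, so that $t\le\exp(2L^6)$. Put $\lambda=\lambda_1\lambda_2\lambda_3=\sum_t1/t$. Then $W(\by)$ is $\lambda^{-4}$ times the number of ways of writing $y_i=t_iz_i$ for $1\le i\le4$.

Fix the $t_i$, split the $z_i$ into residue classes modulo $q$, and compare the sum of $\Psi$ over each class with an integral. As $\Psi$ has gradient $O(L)$, the total error is $O(nLq\exp(2L^6)/P)=O(n^{4/5})$. This gives the stated formula with
\[
V=\int\Psi=\Gamma(5/4)^4+O(1/L),\qquad \widetilde S(q,a)=\frac1\lambda\sum_t\frac{S_4(q,at^4)}{tq}.
\]
If $(t,q)=1$ then $S_4(q,at^4)=S_4(q,a)$, which proves the last assertion.

In general put $s=(t,q)$ and $q'=q/(q,t^4)$. By \eqref{gauss} we have $|S_4(q,at^4)|/q\le C^{\omega(q)}\varpi(q')$, and checking one prime at a time shows that $\varpi(q')\le s\varpi(q)$. The sum of $1/(\lambda t)$ over the $t$ with a given $s$ is at most $1/s$, and there are at most $2^{\omega(q)}$ values of $s$. The bound for $\widetilde S$ follows.
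\end{proof}

\section{Deducing Theorems \ref{th1} and \ref{th2} from Proposition \ref{prop}}

We begin with the weighted form of Theorem \ref{th2}. Let $\mathcal H$ be the set of $\by$ with $m(\by)>0$ and $\tau(m(\by);Q/K,QK)\ge1$.

\begin{lem}\label{lem:H}
We have $\sum_{\by\in\mathcal H}U(\by)\ll n\exp(-L^{2/3}/400)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:weight} and \eqref{means}, the $\by$ with $\omega_*(m(\by))>3L/2$ contribute
\[
\ll(3/2)^{-3L/2}\,n(\log n)^{1/2}\ll n(\log n)^{-1/10}.
\]
For any other $\by\in\mathcal H$ in the support of $U$, write $m(\by)=dd'$ with $Q/K<d\le QK$. Both factors lie in $(Q/K^2,QK]$, and $\omega(d)+\omega(d')\le\omega_*(m(\by))\le3L/2$. Hence $m(\by)$ has a divisor in
\[
\cD=\{d\in(Q/K^2,QK]:\omega(d)\le3L/4\}.
\]
These $\by$ therefore contribute at most
\begin{equation}\label{Dsum}
\sum_{d\in\cD}\ \sum_{\by:\,d\mid m(\by)}U(\by)=\sum_{q\le QK}\beta(q)\sums_aT(q,a),\qquad\beta(q)=\sum_{\substack{d\in\cD\\q\mid d}}\frac1d .
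\end{equation}

The standard bound for the mean of $(3/4)^{\omega(k)}$ shows that, for $n^{1/3}\le x\le n$,
\begin{equation}\label{few}
\#\{k\le x:\omega(k)\le3L/4\}\ll(4/3)^{3L/4}x(\log n)^{-1/4}\ll x(\log n)^{-1/30}.
\end{equation}
For $q\le q_0$ this gives $\beta(q)\ll L(\log n)^{-1/30}/q$. By Lemma \ref{lem:small} and \eqref{conv}, these $q$ contribute $O(nL(\log n)^{-1/30})$ to \eqref{Dsum}.

For all $q$ we have $\beta(q)\ll L/q$, and $\beta(q)=0$ unless $\omega(q)\le3L/4$. By \eqref{few}, at most $Q/K$ integers $q\le QK$ satisfy the last condition. So Proposition \ref{prop} shows that the $q>q_0$ contribute $O(nL\exp(-L^{2/3}/300))$.
\end{proof}

Theorem \ref{th2} follows from Lemma \ref{lem:H} and the case $G=1$ of Lemma \ref{lem:weight}.

\medskip

We turn to Theorem \ref{th1}. The number of solutions of $m=x_1^2+x_2^2$ with $x_1\ge1$ and $x_2\ge0$ is $\rho(m)$. Fixing $y_1,y_2,y_3$ and using the divisor bound, we see that $O(n^{3/4+\eps})$ representations of $n$ have $x_2=0$. So Lemma \ref{lem:weight} gives
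\begin{equation}\label{RU}
R(n)=\sum_{\by}U(\by)\rho(m(\by))+O\big(n/\sqrt{\log L}\big).
\end{equation}
Put $D=Q/K$. On the support of $U$ we have $m=m(\by)>D^2$, and hence $\rho(m)=\Lambda(m)+\Theta(m)$, where
\[
\Lambda(m)=\sum_{\substack{d\mid m\\d\le D}}\big(\chi(d)+\chi(m/d)\big),\qquad
\Theta(m)=\sum_{\substack{d\mid m\\D<d<m/D}}\chi(d).
\]

We have $\Theta(m)\ll L\,\Delta(m,\chi)$, and $\Theta(m(\by))=0$ unless $\by\in\mathcal H$. The Cauchy--Schwarz inequality, \eqref{means} and Lemmas \ref{lem:weight} and \ref{lem:H} give
\begin{equation}\label{Theta}
\sum_{\by}U(\by)|\Theta(m(\by))|\ll nL\exp\big(\tfrac12L^{3/5}-\tfrac1{800}L^{2/3}\big)\ll\frac nL .
\end{equation}

To treat $\Lambda$, use the identities
\[
1_{d\mid m}=\frac1d\sum_{b=1}^{d}e\Big(\frac{-bm}{d}\Big),\qquad
1_{d\mid m}\,\chi(m/d)=\frac{2\mathrm{i}}{4d}\sum_{b=1}^{4d}\chi(b)e\Big(\frac{-bm}{4d}\Big).
\]
Reduce each fraction to lowest terms $a/q$. In $\Lambda(m)$ the first identity produces only odd $q$, and the second only $q$ divisible by $4$. By \eqref{gamma},
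\[
\sum_{\by}U(\by)\Lambda(m(\by))=\sum_{q\le4D}\mathscr L(q)\sums_a\gamma(q,a)T(q,a).
\]
Here $\mathscr L(q)$ is the sum of $\chi(k)/k$ over $k\le D/q$ if $q$ is odd, and over $k\le4D/q$ if $q$ is even. Thus $|\mathscr L(q)|\le1$ and $\mathscr L(q)=\pi/4+O(q/D)$.

By Proposition \ref{prop}, the $q>q_0$ contribute $O(n/L)$. For $q\le q_0$ we apply Lemma \ref{lem:small}. By \eqref{gauss} and \eqref{conv}, the terms with $q>\exp(L^{2/3})$ are negligible both here and in $\fS(n)$. Therefore
\[
\sum_{\by}U(\by)\Lambda(m(\by))=\frac\pi4\,\Gamma(5/4)^4\,\fS(n)\,n+O(n/L).
\]
With \eqref{RU} and \eqref{Theta}, this proves the asymptotic formula.

Finally, $\fS(n)$ is the product of the $p$-adic densities of solutions, and by \eqref{gamma} and \eqref{gauss} these are $1+O(p^{-2})$. For odd $p$, choose $y_i\in\{0,1\}$ with $p\nmid n-\sum y_i^4$. Then $x_1^2+x_2^2\equiv n-\sum y_i^4\pmod p$ has a non-singular solution. For $p=2$, choose $y_i\in\{0,1\}$ with $n-\sum y_i^4\equiv1\pmod4$. Then $x_1=1$ and one of $x_2=0,2$ give a solution modulo $8$. By Hensel's lemma, each density is bounded below by a positive number depending only on $p$. Hence $\fS(n)\asymp1$. \qed

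\section{Proof of Proposition \ref{prop}: moduli far from $\sqrt n$}

We first separate the variables. By a \emph{block sum} we mean
\[
f(\alpha)=\sum_{p_1\sim M_1}\ \sum_{p_2\sim M_2}\ \sum_{p_3\sim M_3}\ \sum_{z\le P/(M_1M_2M_3)}\theta(p_1p_2p_3z)\,e\big(\alpha(p_1p_2p_3z)^4\big),
\]
where $M_j\in\cM_j$ and $\theta(y)=e(\xi\log y)$ for some real $\xi$. Fourier inversion in the variables $\log v_i$ gives, for all $v_i>0$,
\[
\Psi(\bv)=\int_{\mathbb R^4}\widehat\Psi(\boldsymbol\xi)\prod_{i=1}^4e(\xi_i\log v_i)\,d\boldsymbol\xi,\qquad\int|\widehat\Psi|\ll L^{C}.
\]
Expand $W$ as in the proof of Lemma \ref{lem:small}, and split the primes into dyadic ranges. The condition $z\le P/(M_1M_2M_3)$ holds automatically when $p_1p_2p_3z\le P$, so we may impose it before inserting the integral. We obtain
\begin{equation}\label{blocks}
T(q,a)=e(-an/q)\int f_1(a/q)f_2(a/q)f_3(a/q)f_4(a/q)\,d\mu .
\end{equation}
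Here $\mu$ is a complex measure on quadruples of block sums. It has total variation $O(L^C)$ and does not depend on $a$ or $q$.

Since $\theta$ is completely multiplicative, for each $j\in\{1,2,3\}$ a block sum can be written as
\begin{equation}\label{split}
f(\alpha)=\sum_{p\sim M}\theta(p)g(p^4\alpha),\qquad g(\alpha)=\sum_{z\le Z}b(z)e(\alpha z^4),
\end{equation}
where $M=M_j$, $Z=4P/M$ and $|b(z)|\le\prod_{k\ne j}\omega_k(z)\le(\log n)^2$.

\begin{lem}\label{lem:crude}
Let $g$ be as in \eqref{split}, and let $t$ be $1$ or a prime.
\begin{enumerate}
\item[(a)] If $j=2$, then $\displaystyle\sum_{q\le Q/K_0}\frac1q\sum_{a=1}^q|g(at^4/q)|^4\ll Z^4(\log n)^C$.
\item[(b)] If $j=1$ and $\cQ$ is as in Proposition \ref{prop}(b), then
\[
\sum_{q\in\cQ}\frac1q\sum_{a=1}^q|g(at^4/q)|^4\ll Z^4L^C .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By orthogonality, each sum is at most
\[
\sum_{\bz\in[1,Z]^4}|b(z_1)\cdots b(z_4)|\cdot\#\{q:q\mid t^4F_0(\bz)\},
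\]
with $q$ in the relevant set. By \eqref{TK}, $\sum_z|b(z)|^k\ll ZL^C$ for $k=2$ and $k=4$.

In both cases there are $O(Z^2)$ moduli, because $M^2\le K_0$ in (a) and $M^2\le K$ in (b). So, by \eqref{paucity}, the terms with $F_0(\bz)=0$ contribute $O(Z^4L^C)$.

If $F_0(\bz)\ne0$, the number of $q$ is at most $5\tau(|F_0(\bz)|)$ in case (a). In case (b) it is $O(L^4\Delta(|F_0(\bz)|))$, since $\Delta(uv)\le\tau(u)\Delta(v)$ for all $u,v$. Bound $|b(z_1)\cdots b(z_4)|$ by $\sum_i|b(z_i)|^4$, fix $z_i$, and apply Lemma \ref{lem:sieve} and \eqref{means} to the other three variables.
\end{proof}

Proposition \ref{prop}(a) follows from \eqref{blocks}, H\"older's inequality and the next lemma.

\begin{lem}\label{lem:deep}
For every block sum $f$,
\[
\sum_{q_0<q\le Q/K_0}\frac1q\sums_a|f(a/q)|^4\ll n\exp(-L^2/100).
\]
\end{lem}

\begin{proof}
Use \eqref{split} with $j=2$, so that $\exp(L^2)\le M\le\exp(L^3)$, and put $\delta=1/100$. Write $f=f'+f''$, where $f''$ contains the primes $p\sim M$ that divide $q$. There are at most $\log n$ of these. By H\"older's inequality and Lemma \ref{lem:crude}(a), the contribution of $f''$ is
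\[
\ll MZ^4(\log n)^C\ll nM^{-3}(\log n)^C .
\]

Fix $q$, and put $\Phi(a)=|g(a/q)|^2$ for $(a,q)=1$. By Cauchy--Schwarz, $|f'(a/q)|^2\le M\sum_{p\sim M,\,p\nmid q}\Phi(ap^4)$. Parseval's identity for the characters $\psi$ modulo $q$ gives
\[
\sums_a|f'(a/q)|^4\le\frac{M^2}{\varphi(q)}\sum_{\psi}|\widehat\Phi(\psi)|^2\Big|\sum_{p\sim M}\psi(p)^4\Big|^2,\qquad\widehat\Phi(\psi)=\sums_a\Phi(a)\overline{\psi(a)}.
\]
Let $\nu(q)$ be the number of $\psi$ with $|\sum_{p\sim M}\psi(p)^4|>M^{1-\delta}$. For these we use
\[
|\widehat\Phi(\psi)|\le\sum_{a=1}^q|g(a/q)|^2\le q(\log n)^4\big(Z+N(q)\big),
\]
where $N(q)$ counts the pairs $z_1\ne z_2$ in $[1,Z]$ with $q\mid z_1^4-z_2^4$. Applying Parseval's identity again to the other characters, we get
\begin{equation}\label{contract}
\frac1q\sums_a|f'(a/q)|^4\ll\frac{M^{4-2\delta}}q\sums_a|g(a/q)|^4+M^4(\log n)^C\nu(q)\big(Z^2+N(q)^2\big).
\end{equation}
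By Lemma \ref{lem:crude}(a), the first term sums to $O(nM^{-2\delta}(\log n)^C)$, which is acceptable.

To bound $\nu(q)$, call a primitive character $\psi_1$ \emph{bad} if $|\sum_{p\sim M}\psi_1(p)|>\frac12M^{1-\delta}$. For $1\le X\le n$, let $B(X)$ be the number of bad characters of conductor at most $X$. Choose the integer $k$ with $X^2<M^k\le X^2M$, so that $1\le k\le\log n$. The large sieve \cite[Theorem 7.13]{IK}, applied to the $k$th power of the sum over $p$, gives
\[
B(X)\big(\tfrac12M^{1-\delta}\big)^{2k}\le\big(X^2+(2M)^k\big)\,k!\,M^k .
\]
Since $16k\le M^\delta$, it follows that
\[
B(X)\le(16kM^{2\delta})^k\le(X^2M)^{3\delta}.
\]
If $\psi$ is counted by $\nu(q)$, then $\psi^4$ is induced by a bad character, because only $O(\log n)$ primes divide $q$. The map $\psi\mapsto\psi^4$ is at most $2\cdot4^{\omega(q)}$ to one. Hence
\begin{equation}\label{nuq}
\nu(q)\le2\cdot4^{\omega(q)}B(q)\ll q^{7\delta}\qquad(q>q_0).
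\end{equation}
Writing $r$ for the conductor of $\psi_1$, we also have
\[
\sum_{q\le Q/K_0}\nu(q)\ll\frac{Q(\log n)^3}{K_0}\sum_{\substack{\psi_1\text{ bad}\\r\le n}}\frac{4^{\omega(r)}}{r}\ll\frac{QM^{3\delta}(\log n)^3}{K_0}.
\]
So the term with $Z^2$ in \eqref{contract} sums to $O(nM^3(\log n)^C/K_0)$, which is acceptable.

Lastly, for each $z_2$ the solutions of $z_1^4\equiv z_2^4\pmod q$ form $O(q^\eps)$ residue classes to a modulus at least $q^{1/4}$. Indeed, modulo $p^k$ either $p^k\mid z_2^4$, and then $p^{\lceil k/4\rceil}\mid z_1$; or $p^l\,\|\,z_2$ with $4l<k$, and then $z_1$ lies in at most $8$ classes modulo $p^{k-3l}$. Thus $N(q)\ll Z^2q^{-1/4+\eps}$, and \eqref{nuq} gives $\nu(q)N(q)\ll Z^2q_0^{-1/8}$. The divisor bound gives $\sum_qN(q)\ll Z^2n^\eps$. So the term with $N(q)^2$ in \eqref{contract} sums to $O(n^{1+\eps}q_0^{-1/8})$.
\end{proof}

\section{Proof of Proposition \ref{prop}: moduli near $\sqrt n$}

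We need three lemmas. The first says that a sparse set of fractions carries very little of the fourth moment.

\begin{lem}\label{lem:large}
Let $M\in\cM_3$ and
\[
g(\alpha)=\sum_{p\sim M}\theta(p)h(p^4\alpha),\qquad h(\alpha)=\sum_{z\le4P/M}b(z)e(\alpha z^4),
\]
where $|\theta(p)|\le1$ and $|b(z)|\le(\log n)^2$. Let $\cE$ be a set of at most $n\exp(-L^7/2)$ reduced fractions $a/q\in(0,1]$ with $Q/K_0<q\le QK$. Then
\[
\sum_{a/q\in\cE}\frac{|g(a/q)|^4}{q}\ll\frac{n}{K_0}.
\]
\end{lem}

\begin{proof}
Put $H=(PM)^{1/2}$. We first show that
\begin{equation}\label{tail}
\int_{\{\alpha\in[0,1]:\,|g(\alpha)|>3MH\}}|g(\alpha)|^4\,d\alpha\ll\frac{P^2(\log n)^C}{M}.
\end{equation}
We have $g(\alpha)=\sum_{y\le8P}B(y)e(\alpha y^4)$ with $|B(y)|\le(\log n)^3$. For each $p\sim M$ write $g=g_p^\flat+g_p^\sharp$, where $g_p^\flat$ contains the terms with $p\nmid y$. Let $h^+$ equal $|h|$ where $|h|>H$, and $0$ elsewhere. Put $h_p(\alpha)=h^+(p^4\alpha)$.

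Suppose that $|g|>3MH$ at some point. Then $\sum_ph_p\ge\frac23|g|$ there. For each $p$, either $|g_p^\flat|\ge|g|/2$ or $|g_p^\sharp|\ge|g|/2$, and the primes of one of these two kinds have $\sum h_p\ge|g|/3$. In the first case Cauchy--Schwarz gives $|g|^2\le9M\sum h_p^2$, and in the second $|g|\le3\sum h_p$. Hence
\begin{equation}\label{pointwise}
|g|^4\le36M\sum_{p\sim M}|g_p^\flat|^2h_p^2+24\sum_{p\sim M}|g_p^\sharp|^3h_p .
\end{equation}
We integrate the right side over $[0,1]$. By \eqref{paucity}, both $\int|h|^4$ and $\int|g_p^\sharp|^4$ are $O((P/M)^2(\log n)^C)$. So the second sum is acceptable, by H\"older's inequality.

For the first sum put $\Phi=(h^+)^2$. Then
\[
\int_0^1\Phi\le H^{-2}\int_0^1|h|^4\ll\frac{P(\log n)^C}{M^3},\qquad\int_0^1\Phi^2\ll\frac{P^2(\log n)^C}{M^2}.
\]
In terms of the Fourier coefficients of $\Phi$,
\[
\int_0^1|g_p^\flat|^2h_p^2=\sum_{\substack{p\nmid y_1y_2\\p^4\mid y_1^4-y_2^4}}B(y_1)\overline{B(y_2)}\,\widehat\Phi\Big(\frac{y_2^4-y_1^4}{p^4}\Big).
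\]
The terms with $y_1=y_2$ give $O(P^2M^{-3}(\log n)^C)$. There are $O(P^2M^{-4})$ other pairs, since $y_1$ lies in at most four classes modulo $p^4$ once $y_2$ is fixed. By \eqref{paucity}, the number of ways to choose two such pairs with the same value of $y_1^4-y_2^4$ is also $O(P^2M^{-4})$. By Cauchy--Schwarz and Parseval, these pairs give
\[
\ll(\log n)^C\cdot\frac{P}{M^2}\cdot\frac PM .
\]
Summing over $p$ in \eqref{pointwise} proves \eqref{tail}.

The trigonometric polynomial $g$ has degree $O(n)$. It therefore equals its convolution with a de la Vall\'ee Poussin kernel $\mathcal K$ satisfying $\mathcal K(\beta)\ll n/(1+n^2\|\beta\|^2)$, where $\|\beta\|$ is the distance to the nearest integer. By H\"older's inequality,
\[
|g(\alpha)|^4\ll\int_0^1|g(\beta)|^4|\mathcal K(\alpha-\beta)|\,d\beta .
\]
The points of $\cE$ are at least $1/(nK^2)$ apart, so $\sum_{\alpha\in\cE}|\mathcal K(\alpha-\beta)|\ll nK^2$. With \eqref{tail}, this gives
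\[
\sum_{\alpha\in\cE}|g(\alpha)|^4\ll M^6P^2\,\#\cE+\frac{nK^2P^2(\log n)^C}{M}.
\]
Multiply by $K_0/Q=K_0/P^2$, and recall that $\exp(L^5)\le M\le\exp(L^6)$.
\end{proof}

Let $X_1,\dots,X_4$ be non-empty finite sets and $X=X_1\times\cdots\times X_4$. The box norm of $\kappa:X\to\mathbb C$ is defined by
\[
\|\kappa\|_\square^{16}=\E_{\mathbf x^0,\mathbf x^1\in X}\prod_{\mathbf s\in\{0,1\}^4}\mathcal C^{s_1+\cdots+s_4}\kappa(x_1^{s_1},\dots,x_4^{s_4}),
\]
where $\mathcal C$ is complex conjugation. For $F:X\to\mathbb C$ put $\|F\|_r=(\E|F|^r)^{1/r}$.

\begin{lem}\label{lem:box}
Suppose that $|\kappa|\le1$, and that $F_i:X\to\mathbb C$ does not depend on the $i$th coordinate for $1\le i\le4$. Then
\[
|\E\,\kappa F_1F_2F_3F_4|\le\|\kappa\|_\square^{1/4}\prod_{i=1}^4\|F_i\|_4 .
\]
\end{lem}

\begin{proof}
Four applications of Cauchy--Schwarz, each removing one $F_i$, bound the left side by $\|\kappa\|_\square\prod\|F_i\|_\infty$. The Loomis--Whitney inequality \cite{Fi} bounds it by $\prod\|F_i\|_3$. Regard the left side as a multilinear form in four functions of three variables each. Since $\frac14=\frac34\cdot\frac13+\frac14\cdot\frac1\infty$, the multilinear Riesz--Thorin theorem \cite[Theorem 4.4.1]{BL} gives the result.
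\end{proof}

Call $q$ \emph{regular} if $\omega(q)\le L^8$ and $q/(q,n)>\exp(L^8)$. Put
\[
J=\exp(L^{2/3}/2),\qquad Y=2\exp(L^{3/4}).
\]

\begin{lem}\label{lem:phase}
Let $q$ be regular, let $M^{(1)},\dots,M^{(4)}\in\cM_1$, and put $X_i=\{p\sim M^{(i)}:p\nmid q\}$. For $\bp\in X$ define
\[
\kappa_c(\bp)=e\big(-cn\,\bar p_1^{\,4}\bar p_2^{\,4}\bar p_3^{\,4}\bar p_4^{\,4}/q\big).
\]
Then $\|\kappa_c\|_\square^{16}\le2J^{-1/2}$ for all but at most $q\exp(-L^7)$ residues $c$ modulo $q$.
\end{lem}

\begin{proof}
Each $X_i$ has at least $J$ elements, all at most $Y$. Expanding the box norm gives
\[
\|\kappa_c\|_\square^{16}=\E_{p_2,p_2',p_3,p_3',p_4,p_4'}|\sigma(c\vartheta)|^2,
\]
where $p_i,p_i'\in X_i$ and
\[
\vartheta=\prod_{i=2}^4\big(\bar p_i^{\,4}-\bar p_i'^{\,4}\big),\qquad\sigma(u)=\E_{p\in X_1}e(un\bar p^{\,4}/q).
\]
The terms with $p_i=p_i'$ for some $i$ contribute at most $3/J$. There are at most $Y^6$ other tuples. So it suffices to show that, for each of these, $|\sigma(c\vartheta)|>J^{-1/4}$ for at most $qY^{-6}\exp(-L^7)$ residues $c$.

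Let $k=\lceil L^7\rceil$. The mean of $|\sigma(c\vartheta)|^{2k}$ over all $c$ modulo $q$ is the proportion of $(r_1,\dots,r_{2k})\in X_1^{2k}$ for which $q\mid nN$, where $N$ is the integer
\[
N=\prod_{i=2}^4\big(p_i'^{\,4}-p_i^4\big)\cdot(r_1\cdots r_{2k})^4\Big(\sum_{l\le k}r_l^{-4}-\sum_{l>k}r_l^{-4}\Big).
\]
We have $|N|\le2kY^{8k+12}<\exp(L^8)$. Since $q$ is regular, $q\mid nN$ forces $N=0$.

If $N=0$, a prime $r$ occurring $u$ times among $r_1,\dots,r_k$ and $v$ times among the rest satisfies $r^4\mid u-v$. As $r>k$, we get $u=v$. So the second half of the tuple is a permutation of the first, and the mean is at most $k!/J^k$. By Markov's inequality, the proportion of $c$ with $|\sigma(c\vartheta)|>J^{-1/4}$ is at most $(kJ^{-1/2})^k\le Y^{-6}\exp(-L^7)$.
\end{proof}

\textbf{Proof of Proposition \ref{prop}(b).}
By \eqref{blocks}, it suffices to show that any four block sums satisfy
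\begin{equation}\label{goal}
\sum_{q\in\cQ}\frac1q\Big|\sums_a\epsilon_q(a)e(-an/q)\prod_{i=1}^4f_i(a/q)\Big|\ll nL^CJ^{-1/128}.
\end{equation}

\emph{Irregular moduli.} Since $\sum_{q\le x}2^{\omega(q)}\ll x\log x$, the number of irregular $q\le QK$ is
\[
\ll QK\,2^{-L^8}\log n+\tau(n)\exp(L^8).
\]
So at most $n\exp(-L^7/2)$ fractions have an irregular denominator in $\cQ$. By \eqref{split} with $j=3$, Lemma \ref{lem:large} applies to each $f_i$. H\"older's inequality then shows that these $q$ contribute $O(n/K_0)$. From now on we assume that every $q\in\cQ$ is regular.

\emph{Primes dividing $q$.} For a function $F$ of $a$ and $q$, put
\[
\|F\|^4=\sum_{q\in\cQ}\frac1q\sums_a|F|^4 .
\]
Apply \eqref{split} with $j=1$, writing
\[
f_i(\alpha)=\sum_{p\sim M^{(i)}}\theta_i(p)g_i(p^4\alpha).
\]
Lemma \ref{lem:crude}(b) gives
\begin{equation}\label{gnorm}
M^{(i)}\|g_i\|\ll PL^C .
\end{equation}
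Write $f_i=f_i'+f_i''$, where $f_i''$ contains the primes dividing $q$. If $p\nmid q$ then $a\mapsto ap^4$ permutes the reduced residues, so $\|f_i'\|\ll PL^C$ by \eqref{gnorm}. Since $\omega(q)\le L^8$, H\"older's inequality and Lemma \ref{lem:crude}(b) give
\[
\|f_i''\|^4\ll L^{24}M^{(i)}\big(P/M^{(i)}\big)^4L^C\ll nL^CJ^{-6}.
\]
So we may replace each $f_i$ by $f_i'$ in \eqref{goal}.

\emph{The change of variable.} Let $X_i$ and $\kappa_c$ be as in Lemma \ref{lem:phase}, and expand the four sums $f_i'$. For each $\bp\in X$, substitute
\[
a\equiv c\,\bar p_1^{\,4}\bar p_2^{\,4}\bar p_3^{\,4}\bar p_4^{\,4}\pmod q .
\]
Odd fourth powers are $1$ modulo $4$, so $\epsilon_q(a)=\epsilon_q(c)$. The inner sum in \eqref{goal} becomes
\begin{equation}\label{changed}
\sums_c\epsilon_q(c)\sum_{\bp\in X}\kappa_c(\bp)\prod_{i=1}^4F_{i,c}(\bp),
\end{equation}
where, with indices taken modulo $4$,
\[
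F_{i,c}(\bp)=\theta_{i+1}(p_{i+1})\,g_i\big(c\,\bar t_i^{\,4}/q\big),\qquad t_i=\prod_{l\ne i}p_l .
\]
The function $F_{i,c}$ does not depend on $p_i$, and
\begin{equation}\label{same}
\sums_c\|F_{i,c}\|_4^4=\sums_c|g_i(c/q)|^4 .
\end{equation}

Let $\cE_q$ be the set of reduced residues $c$ with $\|\kappa_c\|_\square^{16}>2J^{-1/2}$. For $c\notin\cE_q$, Lemma \ref{lem:box} bounds the sum over $\bp$ in \eqref{changed} by
\[
2J^{-1/128}\prod_{i=1}^4M^{(i)}\|F_{i,c}\|_4 .
\]
Sum over $c$ and $q$ by H\"older's inequality, using \eqref{same} and \eqref{gnorm}. These terms contribute $O(nL^CJ^{-1/128})$ to \eqref{goal}.

It remains to treat $c\in\cE_q$. Fix the four primes, in at most $Y^4$ ways, and let $q$ run over the elements of $\cQ$ coprime to them. By Lemma \ref{lem:phase}, for each $i$ the fractions $c\bar t_i^{\,4}/q$ with $c\in\cE_q$ are distinct modulo $1$ and number at most
\[
(QK)^2\exp(-L^7)\le n\exp(-L^7/2).
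\]
The sum $g_i$ still contains a prime variable from $\cP_3$, and so has the shape required in Lemma \ref{lem:large}. By that lemma and H\"older's inequality, these terms contribute $O(Y^4n/K_0)$.

This proves \eqref{goal}. Since $J^{-1/128}=\exp(-L^{2/3}/256)$, Proposition \ref{prop}(b) follows. \qed

\begin{thebibliography}{99}

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.

\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. London Math. Soc. (2) \textbf{85} (2012), 669--693.

\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{Estimates for smooth Weyl sums on major arcs}, Int. Math. Res. Not. (2024).

\bibitem{CKPS} S. Chan, P. Koymans, C. Pagano and E. Sofos, \emph{Averages of multiplicative functions along equidistributed sequences}, arXiv:2402.08710.

\bibitem{El} P. D. T. A. Elliott, \emph{High-power analogues of the Tur\'an--Kubilius inequality, and an application to number theory}, Canad. J. Math. \textbf{32} (1980), 893--907.

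\bibitem{Fi} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{F} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{FGP} K. Ford, M. R. Gabdullin and K. Pratt, \emph{Integers with many divisors in a dyadic interval}, arXiv:2611.15534.

\bibitem{FW} J. B. Friedlander and T. D. Wooley, \emph{On Waring's problem: two squares and three biquadrates}, arXiv:1211.1823.

\bibitem{Go} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. (2) \textbf{166} (2007), 897--946.

\bibitem{Gr} G. Greaves, \emph{On the representation of a number as a sum of two fourth powers}, Math. Z. \textbf{94} (1966), 223--234.

\bibitem{H57} C. Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. \textbf{97} (1957), 189--210.

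\bibitem{H79} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. (3) \textbf{38} (1979), 115--151.

\bibitem{H81} C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. \textbf{328} (1981), 161--207.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{KT} D. Koukoulopoulos and T. Tao, \emph{An upper bound on the mean value of the Erd\H{o}s--Hooley Delta function}, Proc. London Math. Soc. (3) \textbf{127} (2023), 1865--1885.

\bibitem{LZ} J. Liu and L. Zhao, \emph{Representation by sums of unlike powers}, J. Reine Angew. Math. \textbf{781} (2021), 19--55.

\bibitem{V86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

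\bibitem{V} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Z} L. Zhao, \emph{Exceptional sets in Waring's problem: two squares and $s$ biquadrates}, arXiv:1402.3039.

\end{thebibliography}

\end{document}
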